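\documentclass[12pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\DD}{\mathcal{D}}

\title{Generic finiteness for the Plateau problem in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\ge 0$. We show that an open and dense set of smooth Jordan curves in $\R^3$ bound only finitely many orientable branched minimal surfaces of genus at most $g$. This extends the theorem of B\"ohme and Tromba from disks to all genera. We also show that these surfaces can be required to have pairwise different areas. Both results hold for systems of several curves, and for curves confined to a fixed strictly convex surface.
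\end{abstract}

\maketitle

\section{Introduction}

Every smooth Jordan curve in $\R^3$ bounds a minimal surface, and one would like to know how many it bounds. In this paper we prove that for a generic curve the number is finite in each genus. The surfaces are not assumed to be area minimizing, stable, embedded or unbranched.

The classical results on the number of solutions give conditions for uniqueness. Rad\'o \cite{Ra} treated curves with a convex projection, and Nitsche \cite{Ni} curves of total curvature less than $4\pi$. For generic curves, uniqueness of the least area disk is due to Tromba \cite{Tr}, and uniqueness of the absolutely area minimizing surface to Morgan \cite{Mo1}. Coskunuzer \cite{Co} and Coskunuzer--Etg\"u \cite{CE} obtained such results in the $C^0$ topology for curves on the boundary of a mean convex $3$-manifold.

When all minimal surfaces are counted, uniqueness fails on open sets of curves, and the natural question is finiteness. Some genericity assumption is needed, since Morgan \cite{Mo2} found a system of circles bounding a continuum of minimal surfaces. The basic theorem is that of B\"ohme and Tromba \cite{BT}: the curves in an open and dense set bound finitely many minimal \emph{disks}. In higher genus, the work of White \cite{Wh1} on immersed surfaces and the index theorem of Tomi and Tromba \cite{TT} give generic \emph{isolatedness}. This does not imply finiteness, because the conformal structures of a sequence of solutions may degenerate. Finiteness follows where degeneration can be ruled out, notably for embedded surfaces with extreme boundary \cite{An,Wh2,Wh3}. To our knowledge the general case has remained open in every positive genus.

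Let $\C$ be the space of smooth Jordan curves in $\R^3$, or of disjoint unions of a given number of them, with the $C^\infty$ topology. One may also take for $\C$ the subspace of those lying on a fixed strictly convex surface. All surfaces are orientable and may be branched. Our main result is the following.

\noindent{\bf Theorem 3.1.} {\em For each $g\ge0$ there is an open and dense set $\U_g\subset\C$ such that every $\Gamma\in\U_g$ spans only finitely many minimal surfaces of genus at most $g$. These surfaces are nondegenerate, their branch points are interior and of order one, and their areas are pairwise different.}

It rests on a compactness theorem. The notion of general position is given in Definition~\ref{genpos}.

\noindent{\bf Theorem 4.1.} {\em Suppose that all minimal surfaces of genus at most $g$ spanning $\Gamma$ are in general position. If $\Gamma_j\to\Gamma$ in $\C$, then every sequence of minimal surfaces of genus at most $g$ spanning $\Gamma_j$ has a subsequence that converges smoothly up to the boundary, without change of topology.}

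A sequence of minimal surfaces of bounded genus can lose topology only at finitely many points. At such a point a complete minimal surface bubbles off, and its ends are governed by the sheets of the limit through that point. Transversality removes most configurations of sheets. Four survive perturbation: double curves, points where the boundary curve pierces the surface, simple branch points, and triple points. The first three are handled by the monotonicity formula and the Gauss map.

Triple points are the real difficulty. The bubble would be a complete branched minimal surface with three planar ends and arbitrary genus, and we do not attempt to classify these. Instead we prove an integral identity which shows that the ends of such a surface cannot all decay quickly. It follows that their three normals lie in a set of codimension one (Lemma~\ref{except}), which the triple points of generic solutions avoid.

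Several ideas come from elsewhere. Counting dimensions separately for each branching type is the method of \cite{BT,TT}. The use of monotonicity at points near the boundary follows Ekholm, White and Wienholtz \cite{EWW}. Pairing Jacobi fields at the ends of a complete surface follows P\'erez and Ros \cite{PR}. The principle that a collapsed component imposes a nongeneric condition on the limit is familiar for pseudoholomorphic curves; see \cite{DW}.

Section~2 fixes the terminology and recalls the known results that we need. In Section~3 we deduce the finiteness theorem from the compactness theorem, which is proved independently in Section~4. Section~5 contains some consequences and open questions.

\section{Preliminaries}

We begin with the definitions.

\begin{defn}
A \emph{contour} is a smooth embedding of a finite disjoint union of circles in $\R^3$. We often identify it with its image. The space $\C$ consists either of all contours with a given number of components, or of those that lie on $\partial W$, where $W$ is a fixed smooth strictly convex body. In both cases $\C$ is separable and completely metrizable.
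\end{defn}

\begin{defn}
Let $\Sigma$ be a compact Riemann surface, every component of which has nonempty boundary. A \emph{minimal surface spanning $\Gamma$} is a continuous map $X:\Sigma\to\R^3$ which is harmonic and conformal in the interior and maps $\partial\Sigma$ homeomorphically onto $\Gamma$. Its genus is the sum of the genera of the components of $\Sigma$. In counting, we identify surfaces that differ by a diffeomorphism which is conformal or anticonformal on each component.

We say that $X_j$ \emph{converges smoothly} to $X$ if the maps and the complex structures converge in $C^\infty$ after being pulled back by suitable diffeomorphisms $\Sigma\to\Sigma_j$.
\end{defn}

\begin{lem}[\cite{DHT}]\label{reg}
A minimal surface $X$ spanning $\Gamma$ is smooth up to the boundary. In a conformal coordinate $w$ centered at $q\in\Sigma$ we have $X_w=w^{m}\Psi$, where $\Psi$ is smooth and $\Psi(0)\ne0$. The order $m=m(q)$ is positive at finitely many points, the \emph{branch points}, and is even on $\partial\Sigma$. The Gauss map $N$ is smooth and weakly conformal on $\Sigma$, and
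\[
\int_\Sigma|K|+2\pi\sum_{q\notin\partial\Sigma}m(q)+\pi\sum_{q\in\partial\Sigma}m(q)=\int_\Gamma k_g-2\pi\chi(\Sigma).
\]
\end{lem}

The \emph{angle} $\angle(q)$ is $2\pi(m+1)$ at an interior point and $\pi(m+1)$ at a boundary point. Choose a smooth conformal metric on $\Sigma$ and put $Lu=\Delta u+|\nabla N|^2u$. Solutions of $Lu=0$ are \emph{Jacobi fields}. The surface is \emph{nondegenerate} if no nonzero Jacobi field vanishes on $\partial\Sigma$. We write $\nu$ for the outward unit conormal.

\begin{lem}[\cite{EWW}]\label{mono}
Let $\Omega$ be a compact region of a branched minimal surface $X$. If $y\notin X(\partial\Omega\setminus\partial\Sigma)$, then
\begin{equation}\label{monoeq}
\sum_{q\in\Omega\cap X^{-1}(y)}\angle(q)+2\int_\Omega\frac{((X-y)\cdot N)^2}{|X-y|^4}=\int_{\partial\Omega}\frac{(X-y)\cdot\nu}{|X-y|^2}.
\end{equation}
An arc of $\partial\Omega$ contributes to the right side at most the length of its radial projection to the unit sphere about $y$. If $X$ spans $\Gamma$, its area in any ball of radius $s$ is at most $\frac12s^2\int_\Gamma|k|$.
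\end{lem}

In particular, if equality $\sum\angle(q)=\int(X-y)\cdot\nu\,|X-y|^{-2}$ holds, then the surface is a cone with vertex $y$, and so it is flat.

\begin{lem}[\cite{Os,Sch}]\label{ends}
A complete branched minimal surface $Y$ with finite total curvature and finitely many branch points is conformally a closed Riemann surface with finitely many punctures, on which $\partial Y$ is meromorphic. Each end has a limit normal $e$, and its blow-down covers the plane $e^\perp$ finitely many times. An end is embedded exactly when this multiplicity is one. It is then the graph over $x\in e^\perp$, in the direction $e$, of a function
\begin{equation}\label{graph}
f(x)=c\log|x|+h+\frac{b\cdot x}{|x|^2}+O(|x|^{-2}),\qquad b\in e^\perp,
\end{equation}
and this expansion may be differentiated. If $Y$ is connected and unbranched and has exactly two ends, both embedded, then it is a catenoid.
\end{lem}

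The \emph{angle} of an end is $2\pi$ times its multiplicity. By Schwarz reflection the description of the ends also applies to surfaces bounded by a straight line. Such a surface has one \emph{half end}, whose angle is an odd multiple of $\pi$ and whose limit normal is perpendicular to the line.

The next statement is the standard compactness theorem for bounded total curvature. We recall the proof since we allow branch points.

\begin{lem}[cf.\ \cite{An,Wh2}]\label{weak}
Let $\Gamma_j\to\Gamma$, and let $X_j$ span $\Gamma_j$ with genus at most $g$. Let $Y_j$ be either $X_j$, or $(X_j-y_j)/\lambda_j$ with $\lambda_j\to0$. After passing to a subsequence, there are a finite set $P\subset\R^3$ and a proper branched minimal surface $Y$ such that $Y_j\to Y$ smoothly, as immersions, over compact subsets of $\R^3\setminus P$. In the first case $Y$ spans $\Gamma$ and has genus at most $g$. In the second case $Y$ is complete, has finite total curvature and finitely many branch points, and its boundary is empty or a line.
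\end{lem}

\begin{proof}
By Lemmas~\ref{reg} and~\ref{mono}, the total curvature, the number of branch points and the area ratios of $Y_j$ are bounded. Let $P$ consist of the limits of branch values and the points at which a definite amount of total curvature concentrates. A complete nonflat minimal surface whose boundary is empty or a line has total curvature at least $2\pi$. So the usual blow-up argument bounds the second fundamental form $A$ away from $P$, also at the boundary, and we obtain a limit over $\R^3\setminus P$.

The same argument gives $|Y-p|\,|A|\to0$ near $p\in P$, and \eqref{monoeq} shows that $Y$ becomes radial there. Thus the preimage of a small punctured ball about $p$ consists of finitely many annuli, and one half annulus if $p$ is on the limit boundary. By the area bound and a logarithmic cutoff, these are conformally punctured disks and a punctured half disk. The bounded harmonic map $Y$ extends to the punctures. The limit has no closed component, by the maximum principle. Its genus is at most $g$, since its compact subsets away from the punctures embed in $\Sigma_j$.
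\end{proof}

\begin{defn}\label{genpos}
Let $\E\subset(S^2)^3$ be the set of linearly independent triples that occur as the limit normals of a connected, oriented, complete branched minimal surface as in Lemma~\ref{ends} with exactly three ends, all embedded.

A minimal surface $X$ spanning $\Gamma$ is in \emph{general position} if each nonempty fiber $X^{-1}(p)$ is one of the following:
\begin{enumerate}
\item[(G1)] one unbranched interior point;
\item[(G2)] two unbranched interior points whose normals are not parallel;
\item[(G3)] three unbranched interior points whose normals are linearly independent and do not form a triple in $\E$;
\item[(G4)] one interior branch point of order one, at which $dN\neq0$;
\item[(G5)] one unbranched boundary point, possibly together with one unbranched interior point at which $X$ is transverse to $\Gamma$.
\end{enumerate}
\end{defn}

\section{Finiteness for generic curves}

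In this section we prove the main result, using Theorem~\ref{compact}.

\begin{thm}\label{finite}
For each $g\ge0$ there is an open and dense set $\U_g\subset\C$ such that every $\Gamma\in\U_g$ spans only finitely many minimal surfaces of genus at most $g$. These surfaces are nondegenerate, their branch points are interior and of order one, and their areas are pairwise different.
\end{thm}

We first put nearby surfaces of the same branching type on a common domain.

\begin{defn}
Let $\Sigma$ be a compact oriented surface and $Q\subset\Sigma$ a finite set which includes three \emph{auxiliary} points on each boundary circle. A \emph{slice} is a smooth family $J_t$ of complex structures, with $t$ in a ball, which is independent of $t$ near $Q\cup\partial\Sigma$ and maps diffeomorphically onto an open subset of the Teichm\"uller space of $(\Sigma,Q)$.

A \emph{chart} consists of a slice, an integer $m(q)\geq0$ for each $q\in Q$, and a plane $\Pi_q\subset\R^3$ for each auxiliary point $q$, where $m(q)=0$. A pair $(t,X)$ \emph{lies in the chart} if $X$ is a minimal surface for $J_t$, it has order $m(q)$ at each $q\in Q$, it has no branch points outside $Q$, and its boundary meets $\Pi_q$ transversally at $X(q)$ for each auxiliary $q$.
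\end{defn}

There is a slice through every complex structure, because Beltrami differentials supported in a small disk of each component separate quadratic differentials; see \cite{ES} for the Teichm\"uller theory. Hence countably many charts contain all minimal surfaces with finitely many marked points. Suppose that $X_j\to X$ smoothly, and that the marked points, which include all branch points, converge to distinct points and keep their orders. Then for large $j$ the $X_j$ lie in a chart containing $X$ and converge there.

Let $\Gamma_a$, $a\in\R^k$, be a smooth family of contours, with velocity field $V_{\dot a}$ in the direction $\dot a$. Consider triples $z=(a,t,X)$, where $(t,X)$ lies in a fixed chart and spans $\Gamma_a$, with the norm $\|z\|=|a|+|t|+\sup|X|$. A \emph{secant} at $z$ is a limit of $(z_j-z_j')/\|z_j-z_j'\|$, where $z_j\ne z_j'$ converge smoothly to $z$.

\begin{lem}\label{secant}
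Every such sequence of normalized differences has a smoothly convergent subsequence. If $\dot z=(\dot a,\dot t,\dot X)$ is a linear combination of secants at $z$, and $u=\dot X\cdot N$, then:
\begin{enumerate}
\item $u$ is a Jacobi field, and on $\partial\Sigma$ the vector $\dot X-V_{\dot a}$ is tangent to $\Gamma_a$, so that $u=V_{\dot a}\cdot N$;
\item $\dot X=\dot X(q)+O(|w|^{m(q)+1})$ near each $q\in Q$;
\item if $\dot a=0$, $u=0$, and $\dot X(q)=0$ at the non-auxiliary points of $Q$, then $\dot z=0$.
\end{enumerate}
The same holds, with $\dot a=0$, if $X_j$ and $X_j'$ span one contour $\Gamma_j$, for any convergent sequence $\Gamma_j$.
\end{lem}

\begin{proof}
Write $\Gamma_a$ locally as the zero set of a submersion $F_a$ to $\R^2$, and extend its unit tangent to a field $T_a$. Each surface satisfies
\begin{equation}\label{bvp}
\Delta_{J_t}X=0\ \text{ in }\Sigma,\qquad F_a(X)=0,\quad T_a(X)\cdot\partial_nX=0\ \text{ on }\partial\Sigma,
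\end{equation}
where $\partial_n$ is the normal derivative in a fixed conformal metric near $\partial\Sigma$. The linearized problem has two Dirichlet conditions and one of Neumann type. It is elliptic even at branch points. By the Schauder estimates every $C^l$ norm of $X_j-X_j'$ is $O(\|z_j-z_j'\|)$, which gives the convergence.

Statement (1) is the linearization of minimality and of the boundary condition. The Jacobi equation extends to the branch points by continuity. Statement (2) holds because $dX_j$ and $dX_j'$ vanish to order $m(q)$ at the fixed point $q$.

In (3), $\dot X$ also vanishes at each auxiliary point, since it is tangent there both to $\Gamma_a$ and to $\Pi_q$. Away from the branch points we have $\dot X=dX(v)$ for a vector field $v$ tangent to $\partial\Sigma$. By (2), $v=O(|w|)$ at each point of $Q$. The linearization of conformality says that the derivative of $J_t$ in the direction $\dot t$ is $\mathcal L_vJ_t$. Thus $v$ is holomorphic near $Q$, and so it is smooth and vanishes on $Q$. By the definition of a slice, $\dot t=0$. Now $v$ is holomorphic, is tangent to the boundary, and has three zeros on each boundary circle. Hence $v=0$.
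\end{proof}

\begin{prop}\label{residual}
There is a residual set $\mathcal R\subset\C$ such that every minimal surface spanning a contour in $\mathcal R$ is in general position and nondegenerate.
\end{prop}

\begin{proof}
For a nonempty set $C\subset\Sigma$ of points with the same image, put
\[
\iota(C)=3-\sum_{q\in C}(2m(q)+1)\qquad\text{or}\qquad\iota(C)=1-m(q_0)-\sum_{q\in C\setminus\{q_0\}}(2m(q)+1).
\]
The first formula is used if $C$ consists of interior points, and the second if it contains a boundary point $q_0$. Note that $\iota(\{q\})\le0$ for every branch point $q$.

By Lemma~\ref{except}, the triples in $(S^2)^3$ that are dependent or belong to $\E$ are covered by countably many hypersurfaces $\{G=0\}$ with $dG\ne0$. So if $X$ is degenerate or not in general position, one of the following occurs.
\begin{enumerate}
\item[(a)] There is a set $C$ with $\iota(C)<0$.
\item[(b)] There is a set $C$ of two unbranched interior points with parallel normals.
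\item[(c)] There is a set $C$ of three unbranched interior points whose normals satisfy one of the equations $G=0$.
\item[(d)] There is a set $C$ consisting of an unbranched boundary point and an unbranched interior point at which $X$ is tangent to $\Gamma$.
\item[(e)] There is an interior branch point $q$ of order one with $dN(q)=0$. Put $C=\{q\}$.
\item[(f)] $X$ is degenerate, and all its branch points are interior, of order one, with $dN\ne0$. Put $C=\emptyset$.
\end{enumerate}
Let $Q$ consist of $C$, the branch points and the auxiliary points. Fix a chart, the subset $C$, one of the cases, and $G$ in case (c). There are countably many such choices. Fix also $l$ with $l\ge m(q)+4$ for all $q$.

The corresponding triples $(\Gamma,t,X)$ are covered by countably many sets $\ZZ$, each consisting of those triples for which $\Gamma$ and $X$ lie in small closed $C^l$ balls and $t$ in a small closed ball. Small perturbations in $C^l$ which preserve the prescribed vanishing on $Q$ create no further branching. Hence elliptic regularity for \eqref{bvp} shows that the projection $\ZZ\to\C$ is proper, for smooth convergence in $\ZZ$. Its image is closed, and we have to show that it has no interior.

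\noindent{\bf Claim.} Let $\Gamma_a$, $a\in\R^k$, be a smooth family, and take secants within $\ZZ$. Each linear combination $\dot z$ of secants at $z$ determines linearly a vector $\lambda\in\R^d$ with
\begin{equation}\label{jets}
\ell(u)=B(\dot a,\lambda)\in\R^D,
\end{equation}
and $\dot z\mapsto(\dot a,u,\lambda)$ is injective. Here $d<D$ in cases (a)--(e), and $d=D$ in case (f). The map $B$ is linear, and it involves $V_{\dot a}$ only near $X(Q)$. The $D$ components of $\ell$ are independent real linear combinations of the derivatives
\begin{equation}\label{derivs}
\partial_w^iu(q)\quad(i\ge0,\ q\in Q\setminus\partial\Sigma),\qquad\partial_x^{i-1}\partial_yu(q)\quad(i\ge1,\ q\in Q\cap\partial\Sigma),
\end{equation}
where $w=x+\sqrt{-1}\,y$ and the boundary is $\{y=0\}$. Both $\ell$ and $B$ vary continuously with $z$.

\noindent{\em Proof of the Claim.} Divide the non-auxiliary points of $Q$ into groups: the set $C$, and each other branch point by itself. On a group, $\dot X$ has a common value $\xi$. For a group of interior points we include $\xi\in\R^3$ in $\lambda$. For a group containing a boundary point we have $\xi=V_{\dot a}+sT_a$, and we include $s\in\R$. Injectivity then follows from Lemma~\ref{secant}(3).

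By Lemma~\ref{secant}(2), $u=\xi\cdot N+O(|w|^{m+1})$ at each point of the group. At an interior point, this prescribes the derivatives \eqref{derivs} with $i\le m$, which are $2m+1$ real numbers. At a boundary point it prescribes $m$ of them. So each group contributes $\iota$ to $d-D$. This settles (a) and (f).

At an unbranched interior point $q$ of $C$, the variation of the normal is
\[
\dot N(q)=-\nabla u(q)+dN_q(\xi^\top).
\]
The gradient $\nabla u(q)$ has not yet been used. In case (b) we have $\iota(C)=1$, and linearizing $N(q_1)=\pm N(q_2)$ gives two more equations. In cases (c) and (d) we have $\iota(C)=0$, and linearizing $G=0$ or $N\cdot T_a=0$ gives one more. In each case the new equations are independent in the gradients of $u$, so $d<D$.

In case (e), put $e=N(q)$. Every surface in $\ZZ$ has $N=e+O(|w|^2)$, and therefore $(X-X(q))\cdot e=O(|w|^4)$. Linearizing this, and using $(\dot X-\xi)\cdot(N-e)=O(|w|^4)$, we get
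\[
u=\xi\cdot N-(X-X(q))\cdot\dot e+O(|w|^4).
\]
We add $\dot e\in e^\perp$ to $\lambda$. This group now gives seven equations and five unknowns. The Claim is proved.

Consider the operator
\[
\DD_z(\dot a,u,\lambda)=\bigl(Lu,\ u|_{\partial\Sigma}-V_{\dot a}\cdot N,\ \ell(u)-B(\dot a,\lambda)\bigr)
\]
from $\R^k\times C^{l,\alpha}(\Sigma)\times\R^d$ to $C^{l-2,\alpha}(\Sigma)\times C^{l,\alpha}(\partial\Sigma)\times\R^D$. It is Fredholm of index $k+d-D$.

Let $\Gamma\in\C$, and let $z$ be in the fiber of $\ZZ$ over $\Gamma$. Choose an open set $I\subset\partial\Sigma$ which meets every boundary circle and whose image stays away from $X(Q)$. Every $\psi\in C_c^\infty(I)$ has the form $V\cdot N$ for a field $V$ along $\Gamma$ that vanishes near $X(Q)$. If our contours lie on $\partial W$, then $V$ can be taken tangent to $\partial W$, since $X$ is transverse to $\partial W$ along $I$ by the Hopf lemma. So by Lemma~\ref{runge} there are finitely many fields $V$ such that $\DD_z$ is onto whenever they are among the velocities of the family.

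Surjectivity is an open condition, and the fiber is compact. We can thus choose a single family $\Gamma_a$ in $\C$, with $\Gamma_0=\Gamma$, such that $\DD_z$ is onto on the whole fiber. By properness it is onto on the compact set $Z$ of all points of $\ZZ$ over $\{\Gamma_a:|a|\le\epsilon\}$, for some $\epsilon>0$.

For $z\in Z$, the span $T_z$ of the secants injects into $\ker\DD_z$, which has dimension $k+d-D\le k$. In cases (a)--(e) this dimension is less than $k$. In case (f), take a nonzero Jacobi field $u$ vanishing on $\partial\Sigma$. At each branch point $dN$ has rank two, so there is $\xi$ with $u=\xi\cdot N+O(|w|^2)$. This gives a nonzero element of $\ker\DD_z$ with $\dot a=0$. In all cases, therefore, $\dim T_z\le k$ and the projection $T_z\to\R^k$ is not onto.

By Lemma~\ref{null}, almost every small $a$ lies outside the image of $Z$. Hence $\Gamma$ is not an interior point of the image of $\ZZ$.
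\end{proof}

\begin{proof}[Proof of Theorem~\ref{finite}]
Let $\Gamma\in\mathcal R$, and let $X$ span $\Gamma$.

\noindent{\bf Claim.} Let $X_j$ and $X_j'$ span the same contour $\Gamma_j\to\Gamma$ and converge smoothly to $X$. Then they lie in a chart containing $X$, and they coincide, for all large $j$.

\noindent{\em Proof of the Claim.} Let $q$ be a branch point of $X$, and choose Euclidean coordinates with $N(q)=(0,0,1)$. For a minimal surface $(x_1,x_2,x_3)$ put $\phi_\pm=\partial_w(x_1\pm\sqrt{-1}\,x_2)$ and $\phi_3=\partial_wx_3$, so that $\phi_+\phi_-=-\phi_3^2$. For $X$, one of $\phi_\pm$, say $\phi_+$, has a simple zero at $q$. For $X_j$ it therefore has exactly one zero near $q$, which is simple. At this zero $\phi_3^2$ vanishes to second order, so $\phi_-$ vanishes too. Thus $X_j$ has exactly one branch point near $q$, of order one. The same holds for $X_j'$, and we can put both sequences in a chart containing $X$.

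If they differ for infinitely many $j$, Lemma~\ref{secant} gives a nonzero secant with $\dot a=0$. Since $X$ is nondegenerate, $u=0$. At a branch point $q$ we then have $\dot X(q)\cdot N=O(|w|^2)$ with $dN\ne0$, so $\dot X(q)=0$. This contradicts Lemma~\ref{secant}(3), and proves the Claim.

By the Claim and Theorem~\ref{compact}, $\Gamma$ spans finitely many surfaces $X^1,\dots,X^n$ of genus at most $g$. Around each $X^i$ choose a small closed $C^l$ neighborhood $\mathcal B_i$ in a chart, with $l\geq5$, which contains none of the others and in which all surfaces are nondegenerate. By Theorem~\ref{compact} and the Claim again, $\Gamma$ has a neighborhood $\mathcal V$ with the following property: every surface of genus at most $g$ spanning $\Gamma'\in\mathcal V$ lies in some $\mathcal B_i$, and each $\mathcal B_i$ contains at most one of them. So the contours in $\mathcal V$ have all the required properties, except possibly the one on areas.

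The conormals $\nu^i$ of the $X^i$ are pairwise different fields along $\Gamma$. Indeed, if $\nu^1=\nu^2$, the two surfaces coincide near $\Gamma$ by uniqueness in the Cauchy problem. This identification continues analytically along interior paths that avoid the branch values. It cannot run into the boundary, since by (G5) no interior sheet contains an arc of $\Gamma$. It is single valued and bijective, since distinct points of a surface in general position have distinct germs. It extends over the omitted points, so $X^1$ and $X^2$ are the same surface.

Choose a field $V$ along $\Gamma$ for which the numbers $\int_\Gamma\nu^i\cdot V$ are distinct. If $\Gamma\subset\partial W$, we can take $V$ tangent to $\partial W$, because each $\nu^i$ points out of $W$ and is determined by its tangential part. Let $\Gamma_s$ be a path in $\C$ with initial velocity $V$, and let $X^i_s\in\mathcal B_i$ span $\Gamma_s$, whenever there is such a surface. Its distance from $X^i$ in the chart is $O(s)$, since otherwise there would be a secant with $\dot a=0$. The first variation formula gives
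\[
\operatorname{Area}(X^i_s)=\operatorname{Area}(X^i)+s\int_\Gamma\nu^i\cdot V+o(s).
\]
For small $s\ne0$ these areas are pairwise different. Each $\mathcal B_i$ projects properly to $\C$, so this remains true for all contours near $\Gamma_s$.

Let $\U_g$ be the interior of the set of contours with all the stated properties. We have shown that its closure contains $\mathcal R$, which is dense by Baire's theorem.
\end{proof}

It remains to prove the three lemmas that were used in Proposition~\ref{residual}. The first is the key geometric fact.

\begin{lem}\label{except}
The set $\E$ is contained in a countable union of smooth submanifolds of $(S^2)^3$ of dimension at most five.
\end{lem}

\begin{proof}
Let $Y$ be a surface as in the definition of $\E$, with limit normals $e_i$ and coefficients $c_i,h_i,b_i$ in \eqref{graph}. Let $\Omega_R$ be the compact part of $Y$ bounded by the three curves $|x|=R$. Since $\int_{\partial\Omega_R}\nu=0$, we have $\sum c_ie_i=0$, so all $c_i$ vanish. Since the $e_i$ are independent, we may translate $Y$ so that all $h_i$ vanish as well.

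\noindent{\bf Claim.} At least one $b_i$ is nonzero.

\noindent{\em Proof of the Claim.} Otherwise $f=O(|x|^{-2})$ and $\nabla f=O(|x|^{-3})$ on each end. Hence, for every $a\in\R^3$,
\begin{align*}
\int_{\Omega_R}\bigl(|a|^2-(a\cdot N)^2\bigr)&=\int_{\partial\Omega_R}(a\cdot Y)(a\cdot\nu)=\pi R^2\sum_i\bigl(|a|^2-(a\cdot e_i)^2\bigr)+o(1),\\
\int_{\Omega_R}N&=\frac12\int_{\partial\Omega_R}Y\times dY=\pi R^2\sum_ie_i+o(1).
\end{align*}
Summing the first identity over an orthonormal basis gives $\operatorname{Area}(\Omega_R)=3\pi R^2+o(1)$. Together these show that
\[
\int_{\Omega_R}q(N)=\pi R^2\sum_iq(e_i)+o(1)
\]
for every polynomial $q$ of degree at most two. Choose $a$ with $a\cdot e_i=1$ for all $i$, and take $q(N)=(a\cdot N-1)^2$. We find that $a\cdot N\equiv1$. So the Gauss map is not open, and must be constant. This is impossible, since the $e_i$ are distinct, and the Claim follows.

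Now let $Y_s$ be a smooth family of such surfaces of fixed genus, with $Y_0=Y$. The functions $u=\dot Y\cdot N$ and $v=Y\cdot N$ are Jacobi fields, smooth across the branch points. At the $i$th puncture, $Y_s$ is the sum of a smooth map and $\operatorname{Re}(A_s/w)$, where $A_s\cdot e_i(s)=0$. Also $N=e_i+O(|x|^{-2})$. Therefore
\[
u=-\dot e_i\cdot x+O(1),\qquad v=\frac{2\,b_i\cdot x}{|x|^2}+O(|x|^{-2}),
\]
with the corresponding estimates for the gradients. By Green's formula,
\begin{equation}\label{green}
0=\lim_{R\to\infty}\int_{\partial\Omega_R}(u\,\partial_\nu v-v\,\partial_\nu u)=4\pi\sum_ib_i\cdot\dot e_i .
\end{equation}
By the Claim, this is a nontrivial linear condition on $(\dot e_1,\dot e_2,\dot e_3)$.

Finally, fix the genus. Up to translation, $Y$ is determined by a point of the Teichm\"uller space of surfaces with three marked points and a $\mathbb C^3$-valued meromorphic form $\Phi$ with double poles at these points. Such data lie in a finite dimensional real analytic vector bundle. They are subject to the real analytic equations $\Phi\cdot\Phi=0$ and $\operatorname{Re}\oint\Phi=0$, and to open conditions. The normals $e_i$ are real analytic functions of the leading coefficients of $\Phi$. So the space of these surfaces is a countable union of real analytic manifolds, on each of which the map to $(S^2)^3$ has constant rank. By \eqref{green} the rank is at most five.
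\end{proof}

The second lemma is a form of the Runge approximation theorem, proved by the duality argument of Lax \cite{La}.

\begin{lem}\label{runge}
Let $I\subset\partial\Sigma$ be open and meet every boundary circle. Let $f\in C^{l-2,\alpha}(\Sigma)$ and $\varphi\in C^{l,\alpha}(\partial\Sigma)$. Then there is $u$ with $Lu=f$ and $u|_{\partial\Sigma}-\varphi\in C_c^\infty(I)$, for which the derivatives \eqref{derivs} with $i\le l$ have prescribed values. These values are complex for $q\notin\partial\Sigma$ and $i\ge1$, and real otherwise.
\end{lem}

\begin{proof}
We may assume that $\bar I\cap Q=\emptyset$. Let $\mathcal K$ be the space of Jacobi fields vanishing on $\partial\Sigma$. By unique continuation, the map $\kappa\mapsto\partial_n\kappa|_I$ is injective on $\mathcal K$. By the Fredholm alternative we can therefore solve $Lu=f$ with $u|_{\partial\Sigma}-\varphi\in C_c^\infty(I)$. It remains to realize arbitrary values of the derivatives in the space $\mathcal H$ of Jacobi fields with boundary values in $C_c^\infty(I)$.

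Let $U$ be a union of small disjoint disks and half disks centered at the points of $Q$. Consider Jacobi fields $v$ near $\bar U$ that vanish on $\partial\Sigma$. After rescaling, $L$ is close to the Laplacian on each disk. Solving Dirichlet problems with the data of harmonic polynomials, we see that these local fields realize arbitrary values of the derivatives. By the interior and boundary estimates, it suffices to approximate each such $v$ in $L^2(U)$ by elements of $\mathcal H$.

Let $\omega\in L^2(U)$ be orthogonal to $\mathcal H$. Since $\mathcal K\subset\mathcal H$, we can solve $L\zeta=\omega$ with $\zeta|_{\partial\Sigma}=0$. By Green's formula, $\partial_n\zeta$ annihilates every $\psi\in C_c^\infty(I)$ that is orthogonal to $\partial_n\mathcal K$. After subtracting an element of $\mathcal K$ from $\zeta$, we thus have $\partial_n\zeta=0$ on $I$. By unique continuation $\zeta=0$ outside $U$. Hence $\int\omega v=\int vL\zeta=0$, as required.
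\end{proof}

\begin{lem}\label{null}
Let $Z$ be a compact set of triples $z=(a,t,X)$ in a chart, and let $T_z$ be the span of its secants at $z$. Put $\pi(z)=a\in\R^k$. If $\dim T_z\le k$ and $\pi(T_z)\ne\R^k$ for all $z\in Z$, then $\pi(Z)$ has measure zero.
\end{lem}

\begin{proof}
Given $z\in Z$, choose a continuous linear map $P$ to $\R^k$ which is injective on $T_z$. Then $P$ is bi-Lipschitz on a compact neighborhood $Z'$ of $z$ in $Z$, for otherwise there would be a secant in $\ker P$. So $\pi=F\circ P$ on $Z'$ for some Lipschitz map $F:\R^k\to\R^k$. Let $Pz'$ be a density point of $P(Z')$ at which $F$ is differentiable. The image of $dF$ at this point lies in $\pi(T_{z'})$. Hence the Jacobian of $F$ vanishes almost everywhere on $P(Z')$, and the area formula shows that $\pi(Z')$ has measure zero.
\end{proof}

\section{Compactness of surfaces in general position}

We now prove the compactness theorem. Nothing from Section~3 is used.

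\begin{thm}\label{compact}
Suppose that all minimal surfaces of genus at most $g$ spanning $\Gamma$ are in general position. If $\Gamma_j\to\Gamma$ in $\C$, then every sequence of minimal surfaces of genus at most $g$ spanning $\Gamma_j$ has a subsequence that converges smoothly up to the boundary, without change of topology.
\end{thm}

\begin{rmk}
The hypothesis is applied only to the limit given by Lemma~\ref{weak}. The surfaces in the sequence need not be in general position, and they may have boundary branch points. Since bubbles can form at several scales, we work with a weaker condition that is inherited by the successive blow-ups.
\end{rmk}

\begin{defn}
Let $Y$ be a limit as in Lemma~\ref{weak}. Its \emph{configuration at $y$} is the list of the points of $Y^{-1}(y)$, with their angles and normals. If $Y$ is complete, its \emph{configuration at infinity} is the list of its ends, with their angles and limit normals. Boundary points and half ends are \emph{half} entries, and the others are \emph{full}. A configuration is \emph{rigid} if it is of one of the following types.
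\begin{enumerate}
\item[I.] All entries are full, the total angle is at most $4\pi$, and no two normals are opposite.
\item[II.] There are three entries, full and of angle $2\pi$. Their normals are independent and do not form a triple in $\E$.
\item[III.] There is a half entry of angle $\pi$, and at most one other entry. The latter is full, has angle $2\pi$, and its normal is not perpendicular to the boundary curve.
\end{enumerate}
\end{defn}

A surface in general position has a rigid configuration at every point.

\begin{prop}\label{flat}
Let $Y$ be a complete limit whose configuration at infinity is rigid. Then each component of $Y$ is flat. Moreover, the configuration of $Y$ at every point is rigid, and its normals are among those of the ends.
\end{prop}

\begin{proof}
Suppose first that a nonflat component has ends of type I. Apply \eqref{monoeq} to large compact regions. We find that the total angle at every point is less than $4\pi$, so the component is embedded and unbranched. Its ends therefore have angle $2\pi$. If there were only one end, equality would hold in \eqref{monoeq} at a point of the component, and it would be flat. So there are two ends, and the component is a catenoid by Lemma~\ref{ends}. But the ends of a catenoid have opposite normals.

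In type II the surface is disconnected, by the definition of $\E$. Each component then has ends of type I.

In type III, let $\Lambda$ be the boundary line. A component without boundary has a single end of angle $2\pi$, so it is a plane. Suppose that the component with boundary has only the half end. Then \eqref{monoeq}, centered on $\Lambda$, shows that it is a half plane.

Suppose instead that it has both ends. Far from the origin, one is close to a half plane bounded by $\Lambda$, and the other to a plane transverse to $\Lambda$. So they cross at some point $y\notin\Lambda$, where the total angle is at least $4\pi$. On the right side of \eqref{monoeq} the ends contribute $3\pi$, and $\Lambda$ contributes at most $\pi$. Hence the component is flat and its normal is constant. This contradicts the condition on the normal of the full end.

For the last statement, each component has constant normal. By \eqref{monoeq}, a component without boundary has total angle at any point at most the total angle of its ends. The component with boundary is a half plane.
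\end{proof}

Let $X_j$ be a sequence as in Theorem~\ref{compact}, with Gauss maps $N_j$, and let $X$ be its limit from Lemma~\ref{weak}. Fix $p\in\R^3$. If $p\in\Gamma$, let $S\subset S^2$ be the great circle perpendicular to $\Gamma$ at $p$. Let $H\subset S^2$ consist of the normals of $X$ at the points of $X^{-1}(p)$, together with $S$ if $p\in\Gamma$.

\begin{prop}\label{nobubble}
Let $\eta>0$. If $r$ is small then, after passing to a subsequence, $N_j$ maps $X_j^{-1}(B_r(p))$ into the $\eta$-neighborhood of $H$.
\end{prop}

\begin{proof}
We will use the following property of conformal maps. If $\Omega$ is a compact region, the number of preimages of $v$ under $N_j|_\Omega$, counted with multiplicity, is constant on each component of $S^2\setminus N_j(\partial\Omega)$, apart from the values on components of $\Omega$ where $N_j$ is constant. Those values belong to $N_j(\partial\Omega)$.

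Choose disjoint closed disks $D_1,D_2\subset S^2\setminus H$ of equal area. If $p\in\Gamma$, choose one on each side of $S$. For $B\subset\R^3$ put
\[
\mu_j(B)=\frac1{|D_1|}\int_{D_1\cup D_2}\#\bigl(X_j^{-1}(B)\cap N_j^{-1}(v)\bigr)\,dv .
\]
Define $\mu_j$ in the same way for rescalings of $X_j$.

Consider a subsequence $Y_j$ of $X_j$, or of rescalings of $X_j$ about points tending to $p$, which converges to $Y$ as in Lemma~\ref{weak}. Call a point $y$ \emph{admissible} if the configuration of $Y$ at $y$ is rigid and its normals lie in $H$. In the unrescaled case we consider only $y=p$, which is admissible.

At an admissible point, for small $r$ and large $j$, the Gauss image of the boundary of $Y_j^{-1}(B_r(y))$ is close to $H$. So $\mu_j(B_r(y))$ is an integer, which we may assume is independent of $j$. By smooth convergence away from $y$, it does not change when $r$ is decreased and $j$ is large. We call it the \emph{defect} at $y$. If the defect at $p$ is zero, then the Gauss map covers neither $D_1$ nor $D_2$, and the proposition follows from the property above.

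Suppose then that some admissible point has positive defect. Choose the sequence and the point $y$ so that the defect $d\geq1$ is as small as possible. Let $\bar B_{\lambda_j}(y_j)$ be a ball of least radius that contains $\mu_j$-mass $d-\frac12$ from $B_r(y)$. Then $y_j\to y$ and $\lambda_j\to0$. Let $Y'$ be a limit of $(Y_j-y_j)/\lambda_j$.

\noindent{\bf Claim.} The configuration of $Y'$ at infinity is rigid, and its normals lie in $H$.

\noindent{\em Proof of the Claim.} Let $H'$ consist of the normals of $Y$ at $y$ and the limit normals of $Y'$, together with $S$ if $y$ lies on the boundary of $Y$. Consider the neck
\[
\Omega_j=Y_j^{-1}\bigl(\bar B_r(y)\setminus B_{R\lambda_j}(y_j)\bigr).
\]
Take $r$ small, $R$ large, and then $j$ large. The Gauss image of $\partial\Omega_j$ then lies in an arbitrarily small neighborhood of $H'$. Each component of the complement of this neighborhood contains nearly all of $D_1$ or of $D_2$. Since the neck has $\mu_j$-mass at most $\frac12$, no such component is covered. So the Gauss image of the whole neck lies in that neighborhood. Consequently $\Omega_j$ splits into disjoint pieces, one for each component $H''$ of $H'$.

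Let $\alpha(H'')$ be the total angle of the entries of $Y$ at $y$ with normal in $H''$, and let $\alpha'(H'')$ be the same sum for the ends of $Y'$. Apply \eqref{monoeq}, with center $y_j$, to the corresponding piece. Let $j\to\infty$, and then $r\to0$ and $R\to\infty$. The outer boundary contributes $\alpha(H'')$, and the inner boundary contributes $-\alpha'(H'')$.

The contour meets only the piece corresponding to $S$. It is nearly straight in $B_r(y)$, so it contributes at most $\pi$ in the limit. If $Y'$ has a boundary, the contour passes within $O(\lambda_j)$ of $y_j$, and its part in the neck contributes zero in the limit. Hence
\[
\alpha'(H'')\le\alpha(H''),
\]
with the single exception that $\alpha'(S)\le\alpha(S)+\pi$ when $Y'$ has no boundary.

If the configuration at $y$ has type I or II, these inequalities show that the ends of $Y'$ have type I or II. Suppose that it has type III, so that $\alpha(S)=\pi$. If $Y'$ has a boundary, its ends have type III. If it does not, it has at most one end with normal in $S$ and at most one with normal outside $S$, each of angle $2\pi$. This is of type I. In all cases the normals lie in $H$, and the Claim is proved.

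By Proposition~\ref{flat}, $Y'$ is flat, with normals in $H$, and all its points are admissible. So the mass of the rescaled measures $\mu_j$ concentrates at the finitely many points where the convergence is not smooth. By the choice of $\lambda_j$, the defect at each of these points is at most $d-\frac12$. By the minimality of $d$, all these defects are zero. But the closed unit ball carries mass $d-\frac12$. This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{compact}]
The limit $X$ from Lemma~\ref{weak} spans $\Gamma$ and has genus at most $g$, so it is in general position. Let $p\in P$. By (G1)--(G5), the normals at distinct points of $X^{-1}(p)$ lie in distinct components of $H$. By Proposition~\ref{nobubble}, for small $r$ and large $j$ the set $X_j^{-1}(\bar B_r(p))$ therefore splits into disjoint pieces $\Omega_j^q$, one for each $q\in X^{-1}(p)$. Away from $p$, the piece $\Omega^q_j$ converges smoothly to the sheet of $X$ through $q$. No area concentrates at $p$, by Lemma~\ref{mono}.

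Suppose that $q$ is unbranched. Then the image of $\Omega_j^q$ converges as a varifold to a smooth disk or half disk, with multiplicity one. By Allard's interior or boundary regularity theorem \cite{Al1,Al2}, it is a single smooth graph near $p$, and the convergence is smooth. In particular $X_j$ is an embedding on this piece.

Suppose that $q$ is a branch point. By (G4), $N$ is a diffeomorphism near $q$. The piece $\Omega^q_j$ has one boundary curve, which $N_j$ maps diffeomorphically onto a Jordan curve, and its whole Gauss image lies in a small disk. By the argument principle, $N_j$ maps $\Omega_j^q$ diffeomorphically onto the domain bounded by that curve. Thus $\Omega_j^q$ is a disk, on which the Gauss map provides a conformal coordinate. In this coordinate $X_j$ is harmonic and converges smoothly near the boundary. Hence it converges smoothly on the whole disk.

So each $p\in P$ contributes only disks and half disks, on which the maps and the complex structures converge smoothly. Joining these parametrizations with those over $\R^3\setminus P$ gives diffeomorphisms $\Sigma\to\Sigma_j$ along which $X_j\to X$ smoothly.
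\end{proof}

\section{Further remarks}

A contour in the residual set $\bigcap_g\U_g$ spans only countably many orientable minimal surfaces of finite topology, and no two have the same area. For a Jordan curve, absolutely area minimizing surfaces are smooth up to the boundary \cite{HS}. So such a curve bounds a unique least area disk and a unique absolutely area minimizing surface. For curves on $\partial W$, this is the $C^\infty$ counterpart of the theorems of \cite{CE}, in the case of a strictly convex Euclidean domain. Theorem~\ref{finite} does not bound the genus, and it does not say whether a generic contour spans finitely many minimal surfaces altogether.

Orientability is used in two places. It excludes a catenoidal neck between the two sheets near a simple branch point, and it provides the linear terms of the polynomial $(a\cdot N-1)^2$ in Lemma~\ref{except}. Nonorientable complete minimal surfaces with three planar ends do exist, and invert to Boy's surface \cite{Ku}. It would be interesting to decide whether generic finiteness holds for nonorientable surfaces of bounded topology. One may also ask for a version of Theorem~\ref{finite} in the mean convex $3$-manifolds considered in \cite{CE}.

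\end{document}
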